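\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\rU}{\widetilde U}
\newcommand{\on}{\ \mathrm{on}\ }
\newcommand{\loc}[1]{\langle #1\rangle_{\mathrm{loc}}}
\DeclareMathOperator{\Mot}{Mot}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\Mix}{Mix}
\DeclareMathOperator{\Pers}{Pers}
\DeclareMathOperator{\Perf}{Perf}
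\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Core}{Core}
\DeclareMathOperator{\ECore}{ECore}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Slopes of non-commutative motives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{18G80, 19D35, 19D55, 14A22}
\keywords{Tensor triangular geometry, non-commutative motives, Nil $K$-theory, cyclic homology, persistence modules}

\begin{abstract}
We study the part of the category of localizing motives over $\bbQ$ that is killed by $\bbA^1$-localization. We show that it contains a group of $\otimes$-invertible objects indexed by the real numbers, and that these generate a copy of the tensor category of persistence modules with values in mixed complexes. This copy contains the non-$\bbA^1$-invariant part of the motive of every local complete intersection. It follows that the Hochschild homology of every dg category in characteristic zero carries a canonical real filtration, which computes the difference between $K$-theory and homotopy $K$-theory. We deduce a nilpotence theorem for the $K$-theory of arbitrary dg categories. We also deduce that, over a field of characteristic zero, every prime of the category of compact localizing motives comes from the $\bbA^1$-invariant category.
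\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Non-commutative motives}
Let $k$ be a field of characteristic zero, and let $U:\mathsf{dgcat}_k\to\Mot_k$ be the universal localizing invariant \cite{Tab,CT,BGT}. It inverts Morita equivalences, preserves filtered colimits, and turns exact sequences of dg categories into triangles. Its target is a presentably symmetric monoidal stable $\infty$-category. The unit $\one$ is compact and corepresents non-connective $K$-theory, so we write $K(X):=\Hom(\one,X)$ for any motive $X$. By Efimov's rigidity theorem \cite{Ef1}, the compact objects of $\Mot_k$ are the dualizable ones.

Dell'Ambrogio and Tabuada \cite{DT} raised the problem of describing the tensor triangular geometry of $\Mot_k$ (their $\Mot^l_k$) and of its additive variant. They studied the thick subcategory generated by $\one$. In the additive case they also found that something new happens once the affine line is adjoined: the kernels of Hochschild and periodic cyclic homology become different primes.

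The part of $\Mot_k$ where this happens is the localizing $\otimes$-ideal $\Nil_k$ generated by the cone $N$ of $\one\to U(k[t])$. The quotient $\Mot^h_k$ is the category of $\bbA^1$-invariant motives, and its unit corepresents homotopy $K$-theory $KH$. The localization is smashing \cite[Thm.~8.1]{Ef1}, so there are triangles
\[
e\otimes X\longrightarrow X\longrightarrow X_h ,
\]
where $e$ is the unit of the tensor category $\Nil_k$. We call $e\otimes X$ the \emph{nil part} of $X$.

Efimov showed that $N$ and $e$ corepresent $TR$ and $TC$ on connective algebras. One might therefore expect nil parts to be determined by Hochschild homology. They are not: already the $NK$-groups of a singular variety involve more \cite{CHWW}. In this article we identify an additional parameter, which is a real number.

\subsection*{Persistence modules}
Let $\Lambda=\bbQ[\epsilon]/(\epsilon^2)$, with $\epsilon$ of homological degree $1$. Let $\Mix=\mathcal D(\Lambda)$ be the category of mixed complexes, i.e.\ of complexes with a circle action, with the tensor product over $\bbQ$. Hochschild homology is a colimit preserving symmetric monoidal functor $HH:\Mot_\bbQ\to\Mix$.

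A \emph{persistence module} is a functor $F:(\bbR,\le)^{\mathrm{op}}\to\Mix$ such that $\colim_{b>a}F(b)\simeq F(a)$ for all $a$. Persistence modules form a symmetric monoidal category $\Pers$ under Day convolution. It is generated by the objects $m(a)$, $a\in\bbR$, which are equal to $\bbQ$ on $(-\infty,a)$ and to zero elsewhere. These satisfy $m(a)\otimes m(b)\simeq m(a+b)$, and $m(0)$ is the unit. Categories of this kind are familiar from microlocal sheaf theory \cite{KS,Tam}.

\section{Statement of results}

When $k=\bbQ$ we omit it from the notation. We write $\rU(A)$ for the cone of $\one\to U(A)$.

\begin{theorem}\label{thm:1}
There is a fully faithful, colimit preserving, symmetric monoidal functor
\[
\Phi:\Pers\longrightarrow\Nil
\]
such that $HH(\Phi F)\simeq\colim_{a\to-\infty}F(a)$. Write $V(a):=\Phi(m(a)\otimes V)$ for $V\in\Mix$. Then, for $n\ge2$ and for a variable $z$ of degree $2j$ with $j\in\bbZ$,
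\[
\rU\big(\bbQ[y]/(y^n)\big)\simeq\bigoplus_{w\ge1,\ n\nmid w}\Sigma^{2\lfloor w/n\rfloor}\Lambda(w/n),
\qquad
\rU(\bbQ[z])\simeq\bigoplus_{w\ge1}\Sigma^{2jw}\Lambda(jw).
\]
\end{theorem}

We say that $V(a)$ has \emph{slope} $a$. The motives $e(a):=\bbQ(a)$ form a subgroup of the Picard group of $\Nil$ isomorphic to $\bbR$. The ring $\pi_*\Hom(e,e)$ is $\bbQ[u]$, with $u$ of degree $-2$. The module $\pi_*\Hom(e(a),e(b))$ is free of rank one if $a\le b$ and is zero if $a>b$. Put $e(\infty):=\colim_a e(a)$.

Recall that a derived scheme is \emph{quasi-smooth} if it is locally the derived zero locus of finitely many functions on a smooth scheme. Local complete intersections are examples.

\begin{theorem}\label{thm:2}
\begin{itemize}
\item[(i)] The nil parts of the quasi-smooth derived schemes of finite type over $\bbQ$ generate the same localizing subcategory as the objects $e(a)$ with $a\ge0$. In particular they lie in the image of $\Phi$. The nil part of a smooth scheme has slope $0$.
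\item[(ii)] The localizing subcategory generated by $e(\infty)$ is a $\otimes$-ideal of $\Mot$, and $HH$ restricts to an equivalence from it to $\Mix$.
\end{itemize}
\end{theorem}

Thus, up to $\bbA^1$-invariant motives, the motive of a local complete intersection is a persistence module, and the morphisms and tensor products of these nil parts are those of persistence modules. For an arbitrary dg category $A$ over $\bbQ$, we use the right adjoint $\Psi$ of $\Phi$. Put $\Psi(A):=\Psi(e\otimes U(A))$ and $F^{>a}HH(A):=\Psi(A)(a)$.

\begin{theorem}\label{thm:3}
Let $A$ be any dg category over $\bbQ$.
\begin{itemize}
\item[(i)] Each $F^{>a}HH$ is a localizing invariant, and $\colim_{a\to-\infty}F^{>a}HH(A)\simeq HH(A)$. If $A$ is a connective dg algebra, then $F^{>a}HH(A)\simeq HH(A)$ for all $a<0$.
\item[(ii)] With $n$ and $z$ as in Theorem~\ref{thm:1}, there are natural equivalences
\begin{align*}
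\fib\big(K(A)\to KH(A)\big)&\simeq\Sigma\big(F^{>0}HH(A)\big)_{hS^1},\\
K\big(A[y]/(y^n)\big)&\simeq K(A)\oplus\bigoplus_{w\ge1,\ n\nmid w}\Sigma^{2\lfloor w/n\rfloor+1}F^{>-w/n}HH(A),\\
K(A[z])&\simeq K(A)\oplus\bigoplus_{w\ge1}\Sigma^{2jw+1}F^{>-jw}HH(A).
\end{align*}
\item[(iii)] If $Z$ is as in Theorem~\ref{thm:2}(i), then $\Psi(A\otimes\Perf Z)\simeq\Psi(A)\otimes\Psi(\Perf Z)$.
\end{itemize}
\end{theorem}

No connectivity or finiteness hypothesis is made on $A$. For example, (ii) and (iii) give $NK(A\otimes\Perf S)\simeq NK(A)\otimes HH(S)$ for every smooth scheme $S$.

We now return to an arbitrary field $k$ of characteristic zero.

\begin{theorem}\label{thm:4}
Let $Y\in\Mot_k$ and $f\in K_n(Y)$. If $f$ vanishes in $KH_n(Y)$ and in $HH_n(Y/k)$, then $f^{\otimes m}=0$ in $K_{mn}(Y^{\otimes m})$ for some $m$.
\end{theorem}

\begin{corollary}\label{cor:5}
The $\bbA^1$-localization detects $\otimes$-nilpotence of morphisms between compact objects of $\Mot_k$. Hence the map of Balmer spectra
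\[
\Spc\big((\Mot^h_k)^c\big)\longrightarrow\Spc\big(\Mot_k^c\big)
\]
is surjective, and the non-zero smashing ideal $\Nil_k$ contains no non-zero compact object.
\end{corollary}

The situation changes if the affine line is adjoined. Following \cite{DT}, let $\Core^l$ be the thick subcategory of $\Mot$ generated by $\one$, and let $\ECore^l$ be the thick tensor subcategory generated by $U(\bbQ[t])$.

\begin{proposition}\label{prop:6}
The kernel of $HH$ is a closed point of $\Spc(\ECore^l)$, and its complement is homeomorphic to $\Spc(\Core^l)$.
\end{proposition}

The closest earlier work is Efimov's. Proposition~\ref{prop:zero}(i) below is a characteristic zero form of his corepresentability theorem \cite[\S9]{Ef1}, and we prove it by his method. He also showed that the motive of the bounded derived category of the dual numbers is not generated by connective algebras \cite{Ef1}, and he computed Nil groups of certain abelian categories \cite{Ef2}. In our terms, that motive has negative slopes.

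The formula for $NK$ obtained from Theorem~\ref{thm:3}(ii) with $j=0$ is modelled on the one of Corti\~nas, Haesemeyer, Walker and Weibel \cite{CHWW} for commutative rings. Konovalov \cite{Kon} has extended their cdh-local Hochschild homology to stable categories. These works concern the single value $a=0$. Relations between truncated polynomial algebras and free algebras appear in the work of Land and Tamme \cite{LT}. Theorem~\ref{thm:2}(ii) is a motivic form of the Dundas--McCarthy theorem \cite{DM}. To our knowledge the invertible objects $e(a)$, the embedding $\Phi$, the real filtration and Theorem~\ref{thm:4} are new.

We do not know whether $\Phi$ is an equivalence, nor whether Theorem~\ref{thm:2}(i) holds for all varieties. We also do not compute the spectrum of $(\Mot^h_k)^c$.

\section{Preliminaries}

\subsection{Notations}
Degrees are homological and $\Hom$ denotes the mapping spectrum. We write $\langle-\rangle$ and $\loc{-}$ for thick and localizing closures. Schemes are separated and of finite type over $\bbQ$. We write $U(Z)$ for the motive of $\Perf Z$, and $U(Z\on W)$ for the motive of the perfect complexes supported on $W$.

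For $V\in\Mix$, the mixed complex $V\otimes\Lambda$ is free on the underlying complex of $V$, and it belongs to $\langle V\rangle$. Hence \emph{every non-zero object of $\Mix$ generates $\Mix$ as a localizing subcategory}. We call the objects of $\langle\Lambda\rangle$ \emph{perfect}. The dual $E\simeq\Sigma^{-1}\Lambda$ of $\Lambda$ is the algebra of cochains on the circle, and $\Hom(\bbQ,E\otimes V)$ is the underlying complex of $V$.

Put $J_n:=\bbQ[y]/(y^n)$ and $Y_n:=\rU(J_n)$, for $n\ge2$. We have
\begin{equation}\label{eq:HH}
HH(N)\simeq\bigoplus_{w\ge1}\Lambda,\qquad HH(Y_n)\simeq\bigoplus_{w\ge1,\ n\nmid w}\Sigma^{2\lfloor w/n\rfloor}\Lambda ,
\end{equation}
where $w$ is the degree in the variable; see \cite[\S5.4]{Lod}.

\subsection{Motives of schemes}
Besides localization and Zariski descent \cite{TT}, we use three standard facts.
\begin{itemize}
\item[(S1)] $U(\bbG_m)$ and $U(\bbA^1\on0)$ lie in $\langle\one,N\rangle$. The fiber of the forgetful map $U(\bbA^1\on0)\to\one$ is $\Sigma^{-1}N$. This follows from $U(\mathbb P^1)\simeq\one\oplus\one$.
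\item[(S2)] Let $S'\to S$ be a proper birational map of smooth schemes. Let $Z$ be a derived scheme over $S$ and $\pi:Z'\to Z$ the derived base change. Then $\pi_*$ preserves perfect complexes and $\pi_*\pi^*\simeq\id$. So $U(Z)$ is a retract of $U(Z')$.
\item[(S3)] Let $S\to\bbA^{d-r}\times\bbA^r$ be \'etale, with second component $z$. Put $W=z^{-1}(0)$, and let $Z_0\subset\bbA^r$ be a closed subscheme containing $0$. Then
\[
U(z^{-1}Z_0\on W)\simeq U(W)\otimes U(Z_0\on0).
\]
\end{itemize}
For (S3), remove from $S\times_{\bbA^d}(W\times\bbA^r)$ the complement of the diagonal in $W\times_{\bbA^{d-r}}W$. The result is an \'etale neighbourhood of $W$ both in $S$ and in $W\times\bbA^r$, and \'etale excision \cite[Thm.~2.6.3]{TT} applies.

\subsection{The motive of the affine line}
Let $\cP$ be the localizing subcategory of $\Mot$ generated by the connective dg algebras. It is closed under tensor products and contains the motives of schemes. For $X,Z\in\Mot$, put
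\[
C(X,Z):=\mathrm{cone}\big(\Hom(X,Z)\to\Hom_{\Mix}(HH(X),HH(Z))\big).
\]
For $X=\one$ the map is the Chern character $K\to HC^-$; see \cite{Chern}. Goodwillie's theorem says that this map is an equivalence on relative terms for nilpotent extensions of connective dg $\bbQ$-algebras; see \cite{Goo} and \cite[Thm.~7.0.0.2]{DGM}. Since $HH(Y_n)$ is free, $C(\one,Y_n\otimes-)$ preserves colimits. Therefore
\begin{equation}\label{eq:good}
C(\one,Y_n\otimes Z)=0\qquad\text{for all }Z\in\cP .
\end{equation}

Let $X_n$ be the fiber of the forgetful map $U(\mathcal D^b(J_n))\to\one$, where $\mathcal D^b$ refers to finite-dimensional modules. The colimit of the categories $\mathcal D^b(J_n)$ is the category of perfect complexes on $\bbA^1$ supported at $0$. By (S1),
\begin{equation}\label{eq:colimN}
\Sigma^{-1}N\simeq\colim_nX_n .
\end{equation}

\begin{proposition}\label{prop:zero}
Let $\cT_0:=\loc{N}$.
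\begin{itemize}
\item[(i)] $C(X,Z)=0$ for $X\in\cT_0$ and $Z\in\cP$, and $HH:\cT_0\to\Mix$ is an equivalence.
\item[(ii)] $\cT_0$ is closed under tensor products.
\item[(iii)] $\cT_0\otimes U(S)\subset\cT_0$ for every smooth scheme $S$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) We first claim that the bimodule $J_n$ lies in $\Perf(J_n)\otimes\mathcal D^b(J_{2n})$. This is the thick subcategory generated by $J_n\otimes\bbQ$ in the derived category of $T=\bbQ[y,y']/(y^n,y'^{2n})$. The $T$-module $J_n$ has a periodic resolution with differentials $y-y'$ and $g=\sum_{i+j=2n-1}y^iy'^j$. The element $g$ vanishes in $T'=T/(y'^n)$. So the resolution maps to the two-term complex $T'\xrightarrow{y-y'}T'$, and this exhibits $J_n$ as a retract of that complex. Since $T'$ is filtered by copies of $J_n\otimes\bbQ$, the claim follows.

This bimodule defines a map $\one\to Y_n\otimes X_{2n}$. The tensor product over $J_n$ defines a pairing $X_n\otimes U(J_n)\to\one$. The pairing factors through $X_n\otimes Y_n$, because pairing with the free module is the forgetful map. The composite
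\[
X_n\longrightarrow X_n\otimes Y_n\otimes X_{2n}\longrightarrow X_{2n}
\]
is induced by $M\mapsto M\otimes_{J_n}J_n$, so it is the transition map. Since $HH$ is symmetric monoidal, the restriction $C(X_{2n},Z)\to C(X_n,Z)$ factors through $C(\one,Y_n\otimes Z)$. By \eqref{eq:good} and \eqref{eq:colimN}, $C(N,Z)=0$ for $Z\in\cP$. This gives the first assertion. As $\cT_0\subset\cP$, the functor $HH$ is fully faithful on $\cT_0$. Its image is a non-zero localizing subcategory, hence is all of $\Mix$.

(ii) Suppose that $X\in\cP$ satisfies $C(X,Z)=0$ for all $Z\in\cP$. Then $X\in\cT_0$. Indeed, choose $X'\in\cT_0$ with $HH(X')\simeq HH(X)$; this isomorphism and its inverse lift to mutually inverse maps. The argument of (i), applied to $X_n\otimes X_n$ and $Y_n\otimes Y_n$, shows that this criterion applies to $X=N\otimes N$.

(iii) The motives $X$ with $\cT_0\otimes X\subset\cT_0$ form a localizing subcategory $\cK_0$. It is closed under tensor products and contains $\one$ and $N$. If $S$ is smooth and projective, then $U(S)$ is self-dual, so $C(N\otimes U(S),Z)\simeq C(N,U(S)\otimes Z)=0$ for $Z\in\cP$. By the criterion, $U(S)\in\cK_0$.

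In general we use induction on $\dim S$. By descent and resolution of singularities \cite{Hir}, we may assume that $S$ is dense and open in a smooth projective $\bar S$. It suffices to show that $U(\bar S\on W)\in\cK_0$ for every closed $W$ of smaller dimension. Choose an open $S'\subset\bar S$ meeting $W$, on which $W$ is cut out by some of the \'etale coordinates. There is a triangle
\[
U(\bar S\on W\smallsetminus S')\to U(\bar S\on W)\to U(S'\on W\cap S').
\]
The first term is in $\cK_0$ by noetherian induction. The third is in $\cK_0$ by (S3), (S1) and the induction on dimension.
\end{proof}

By (i), there is an object of $\cT_0$ with a map $\iota$ to $\one$ such that $HH(\iota)$ is invertible. By (i) and (ii), $N\otimes\iota$ is invertible. Hence this object is the unit $e$ of $\Nil$. \emph{From now on we identify $\Mix$ with the tensor subcategory $\cT_0=\loc{e}$ of $\Nil$}, so that $\bbQ$ corresponds to $e$. In particular $\Nil$ is $\bbQ$-linear, and $\cT_0\otimes X\subset\loc{X}$ for every $X\in\Nil$.

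\subsection{Weights}
Given an object $X\in\Nil$ with an automorphism $\theta$, and $w\in\bbZ$, let $X^{(w)}$ be the fiber of $X\to X[(\theta-2^w)^{-1}]$. This is an exact functor of the pair $(X,\theta)$.

A \emph{graded dg algebra} is a dg algebra $A=\bigoplus_wA_w$ with an additional grading, called the weight, which the differential preserves. Let $\theta$ act on $A_w$ by $2^w$, and put $A^{(w)}:=(e\otimes U(A))^{(w)}$. The next lemma is a variant of the Witt vector action on $NK$; compare \cite{Wei}.

\begin{lemma}\label{lem:wt}
Let $A$ and $B$ be graded dg algebras.
\begin{itemize}
\item[(i)] $e\otimes U(A)\simeq\bigoplus_wA^{(w)}$, and $\theta$ acts on $A^{(w)}$ by $2^w$. Hence $HH(A^{(w)})$ is the weight $w$ part of $HH(A)$, and $(A\otimes B)^{(w)}\simeq\bigoplus_{i+j=w}A^{(i)}\otimes B^{(j)}$.
\item[(ii)] Suppose that the homology of $A$ has only weights $\ge0$. Then $A^{(w)}=0$ for $w<0$, and $A^{(0)}\simeq e\otimes U(A_0)$. The cone of $U(A_0)\to U(A)$ lies in $\Nil$ and is $\bigoplus_{w>0}A^{(w)}$. The same holds with the signs reversed.
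\end{itemize}
\end{lemma}

\begin{proof}
Put $X=e\otimes U(A)$ and $G=e\otimes U(\bbQ[s^{\pm1}])\in\cT_0$. The homomorphism which multiplies $A_w$ by $s^w$ gives a coassociative map $c:X\to X\otimes G$. The mixed complex $G$ is connective, with $H_0(G)=\bbQ[s^{\pm1}]$. So maps from $G$ or $G\otimes G$ to a sum of copies of $e$ are the same as linear maps on $H_0$.

Let $\gamma:G\to\bigoplus_we$ be the identity on $H_0$. Put $q=(\id\otimes\gamma)c:X\to\bigoplus_wX$, with components $\pi_w$. Let $p:\bigoplus_wX\to X$ be the map with the same components. If $\Theta$ acts by $2^w$ on the $w$-th summand, then $q\theta=\Theta q$ and $\theta p=p\Theta$. By coassociativity the $\pi_w$ are orthogonal idempotents, and $pq=(\id\otimes\varphi)c$, where $\varphi(s^w)=1$ for all $w$. Thus $\varphi$ is evaluation at $s=1$, and $pq=\id$. The idempotent $qp$ commutes with $\Theta$. It is diagonal, because $\Theta-2^w$ is invertible on the complement of the $w$-th summand. So $X$ is the sum of the images of the $\pi_w$, which proves (i).

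For (ii) we may assume that $A_w=0$ for $w<0$. Then $c$ comes from a homomorphism $A\to A[s]$. So $\pi_w=0$ for $w<0$, and $\pi_0$ is induced by evaluation at $s=0$, that is, by $A\to A_0\to A$. The difference of the evaluations at $1$ and at $0$ is a map $U(\bbQ[s])\to\one$ which factors through $N$. Hence the complement of $U(A_0)$ in $U(A)$ is a retract of $U(A)\otimes N$.
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}

The proof uses a general criterion for producing invertible objects (Lemma~\ref{lem:line}) and three computations. The first produces the integer slopes. The second relates $J_n$ to a periodic algebra. The third, a blow-up, extracts $n$-th roots.

\begin{definition}
A \emph{line} is a $\otimes$-invertible object $L$ of $\Nil$ with $HH(L)\simeq\bbQ$. An object is \emph{pure of type $L$} if it belongs to $L\otimes\cT_0$.
\end{definition}

The functor $HH:L\otimes\cT_0\to\Mix$ is an equivalence. So a non-zero pure object generates $L\otimes\cT_0$ as a localizing subcategory, and its type is unique up to isomorphism. Types multiply under tensor products.

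\begin{lemma}\label{lem:line}
Let $X,X'\in\Nil$ have non-zero Hochschild homology of finite total dimension. If $X\otimes X'$ is pure, then $X$ and $X'$ are pure.
\end{lemma}

\begin{proof}
After twisting $X'$ by a line, we have $\loc{X}\otimes\loc{X'}\subset\cT_0$. The object $X\otimes X'$ is non-zero, so it generates $\cT_0$. If $W\in\loc{X}$ and $HH(W)=0$, then $W\otimes X'=0$, and hence $W\simeq W\otimes e=0$. So $HH$ is conservative on $\loc{X}$, and likewise on $\loc{X'}$.

Taking finite sums of shifts of $X\otimes\Lambda$ and $X'\otimes\Lambda$, we find non-zero objects $V\in\loc{X}$ and $V'\in\loc{X'}$ such that $HH(V)$ and $HH(V')$ are dual to each other. Since $V\otimes V'\in\cT_0$, the duality maps lift to $e\to V'\otimes V$ and $V\otimes V'\to e$. The two zigzag composites are invertible by conservativity. So $V$ is dualizable, with dual $V'$. For $W\in\loc{X}$ we get $C(V,W)\simeq C(e,V'\otimes W)=0$.

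Thus $HH$ is fully faithful on $\loc{V}$, and so maps it onto $\Mix$. Choose $L\in\loc{V}$ with $HH(L)\simeq\bbQ$, and choose $L'\in\loc{V'}$ in the same way. Then $L\otimes L'$ lies in $\cT_0$ and has Hochschild homology $\bbQ$, so it is $e$. Hence $L$ and $L'$ are inverse lines. Finally, $X\otimes L'$ and $X'\otimes L$ lie in $\cT_0$.
\end{proof}

\medbreak
\textbf{Computation 1:} Let $z$ be a variable of even degree and non-zero weight. The kernel of $\Perf\bbQ[z]\to\Perf\bbQ[z^{\pm1}]$ is generated by the cone of $z$. The endomorphism algebra of this cone is exterior, on a class of degree $-|z|-1$ whose weight is opposite to that of $z$.

Let $R=\bbQ[x^{\pm1}]$, with $x$ of degree $2$ and weight $1$. Each $HH(R^{(m)})$ is two-dimensional. Taking $z=x^{-1}$, we obtain triangles
\[
\Lambda^{(m)}\to\bbQ[x^{-1}]^{(m)}\to R^{(m)},
\]
where $\Lambda$ is here regarded as a graded dg algebra with $\epsilon$ of weight $1$. By Lemma~\ref{lem:wt}(ii), $R^{(0)}\in\cT_0$, and $R^{(m)}\simeq\Sigma\Lambda^{(m)}$ for $m>0$.

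Let $A$ be a graded dg algebra with a central invertible cycle $v$ of degree $2$ and weight $n>0$. Multiply the weights of $R$ by $n$. Then $A\otimes R\cong A\otimes\bbQ[s^{\pm1}]$, where $s=xv^{-1}$ has degree and weight zero. So $A^{(w)}\otimes R^{(m)}$ is a retract of $A^{(w+mn)}\otimes U(\bbG_m)$, and
\begin{equation}\label{eq:per}
A^{(w)}\otimes R^{(m)}\in\loc{A^{(w+mn)}}.
\end{equation}

Take $A=R$. Then $R^{(m)}\otimes R^{(-m)}\in\cT_0$, so each $R^{(m)}$ is pure by Lemma~\ref{lem:line}. Denote its type by $e(m)$. By \eqref{eq:per}, $e(m)\otimes e(m')\simeq e(m+m')$. The object $\Lambda^{(m)}$ is pure of type $e(m)$ for $m\geq0$. For general $A$, applying \eqref{eq:per} with $m$ and $-m$ gives
\begin{equation}\label{eq:per2}
\loc{A^{(w+mn)}}=e(m)\otimes\loc{A^{(w)}}.
\end{equation}

Now let $z$ have degree $2j\ne0$ and weight $j$. For $w\ge1$, the localization sequence gives $\bbQ[z]^{(jw)}\simeq\bbQ[z^{\pm1}]^{(jw)}$. Moreover $\bbQ[z^{\pm1}]\otimes R\cong\bbQ[s^{\pm1}]\otimes R$, with $s=zx^{-j}$. So $\bbQ[z]^{(jw)}\otimes R^{(0)}$ is pure of type $e(jw)$. Since $R^{(0)}$ generates $\cT_0$, the object $\bbQ[z]^{(jw)}$ is pure of type $e(jw)$.

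\medbreak
\textbf{Computation 2:} Give $y$ weight $1$, and let $t$ have degree $-2$ and weight $-n$. Let $M$ be the free $\bbQ[y,t]$-module on $1$ and $\zeta$, where $\zeta$ has degree and weight $1$. Write $\partial=\partial/\partial\zeta$ and $\delta=y\partial+ty^{n-1}\zeta$, so that $\delta^2=ty^n$. Let $B_n$ be the graded dg algebra $\mathrm{End}_{\bbQ[y,t]}(M)$, with differential $[\delta,-]$. The element $\eta=\partial-ty^{n-2}\zeta$ is a cycle, and $d\zeta=y$. So $H(B_n)=\bbQ[t]\oplus\bbQ[t]\eta$. This has weights $\le0$, and its weight zero part is $\bbQ$.

We recall why $\Perf B_n\simeq\mathcal D^b(J_n)$; compare \cite{Eis}. Replace $J_n$ by the Koszul algebra $J=\bbQ[y,\xi]$, with $d\xi=y^n$. The semi-free $J$-module
\[
P=J\otimes_{\bbQ[y]}M\otimes_{\bbQ[t]}\big(\bbQ[t^{\pm1}]/t\bbQ[t]\big),\qquad d_P=d_J+\delta-\xi t ,
\]
base changes to the periodic resolution of $\bbQ$ over $J_n$. The algebra $B_n$ acts on $P$, and the classes $t^i$ and $t^i\eta$ map to a basis of $\mathrm{Ext}^*_{J_n}(\bbQ,\bbQ)$. As $\bbQ$ generates $\mathcal D^b(J_n)$, we get the equivalence, and it commutes with $\theta$.

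The cone of $t$ on $P$ is a shift of the complex $J_n\xrightarrow{y}J_n$, which generates $\Perf J_n$ because $y$ is nilpotent. So, with $M_n:=B_n[t^{-1}]$, there are triangles $J_n^{(w)}\to B_n^{(w)}\to M_n^{(w)}$. By Lemma~\ref{lem:wt}(ii),
\begin{equation}\label{eq:M}
M_n^{(w)}\simeq\Sigma J_n^{(w)}\ \ (w>0),\qquad M_n^{(0)}\in\cT_0,\qquad M_n^{(w)}\simeq B_n^{(w)}\ \ (w<0),
\end{equation}
and
\begin{equation}\label{eq:XY}
Y_n\simeq\bigoplus_{w>0}J_n^{(w)},\qquad X_n\simeq\bigoplus_{w<0}B_n^{(w)} .
\end{equation}
Formula \eqref{eq:per2} applies to $A=M_n$ with $v=t^{-1}$. In particular $J_n^{(n)}$ is pure of type $e(1)$. (By \eqref{eq:HH}, it is therefore zero.)

\medbreak
\textbf{Computation 3:} Let $Z=\Spec(J_n\otimes J_n)\subset\bbA^2$, and let $Z'$ be its derived pull-back to the blow-up of $\bbA^2$ at the origin. Let $\theta$ act by scaling. On the chart $y_2=sy_1$, the functions on $Z'$ form the Koszul algebra
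\[
\bbQ[y_1,s,\xi_1,\xi_2],\qquad d\xi_1=y_1^n,\quad d\xi_2=s^ny_1^n .
\]
Putting $\epsilon=\xi_2-s^n\xi_1$ identifies this algebra with $J_n\otimes\Lambda\otimes\bbQ[s]$. Here $\epsilon$ has weight $n$ and $s$ has weight $0$. The other chart is the same, and on the intersection $s$ is inverted.

The retraction of (S2) and the Mayer--Vietoris triangle commute with $\theta$. By Proposition~\ref{prop:zero}(iii), it follows that $(J_n\otimes J_n)^{(w)}$ belongs to $\loc{(J_n\otimes\Lambda)^{(w)}}$. The object $(J_n\otimes\Lambda)^{(w)}$ is $J_n^{(w)}$ for $0<w<n$. For $w=n$ it is the sum of $J_n^{(n)}$ and of the object $\Lambda^{(1)}$ of Computation~1, so it is pure of type $e(1)$. Hence, for $i,j\ge1$,
\begin{equation}\label{eq:blow}
J_n^{(i)}\otimes J_n^{(j)}\in
\begin{cases}
\loc{J_n^{(i+j)}}& \text{if } i+j<n,\\
e(1)\otimes\cT_0& \text{if } i+j=n.
\end{cases}
\end{equation}

\subsection{Rational slopes}

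\begin{proposition}\label{prop:rat}
The assignment $m\mapsto e(m)$ extends to a homomorphism $a\mapsto e(a)$ from $\bbQ$ to the group of isomorphism classes of lines, such that $J_n^{(w)}$ and $B_n^{(w)}$ are pure of type $e(w/n)$ for all $n$ and $w$. If $w>0$ and $n\nmid w$, then $J_n^{(w)}$ and $B_n^{(-w)}$ are non-zero.
\end{proposition}

\begin{proof}
For $0<i<n$ we have $HH(J_n^{(i)})\simeq\Lambda$. By \eqref{eq:blow} and Lemma~\ref{lem:line}, $J_n^{(i)}$ is pure. Let $L_n$ be the type of $J_n^{(1)}$. By \eqref{eq:blow} again, $J_n^{(i)}$ has type $L_n^{\otimes i}$, and $L_n^{\otimes n}\simeq e(1)$. By \eqref{eq:per2} and \eqref{eq:M}, every $M_n^{(w)}$ is pure of type $L_n^{\otimes w}$, and it is non-zero if $n\nmid w$.

It remains to show that $L:=L_n$ and $L':=L_{nd}^{\otimes d}$ are isomorphic. The homomorphism $y\mapsto y^d$ induces a map $f:J_n^{(1)}\to J_{nd}^{(d)}$. It sends the generator $y$ of Hochschild homology to the generator $y^d$, so $HH(f)$ is invertible. The source and target of $f^{\otimes n}$ are both pure of type $e(1)$, so $f^{\otimes n}$ is invertible. It factors through $f\otimes\id^{\otimes(n-1)}$. Hence a non-zero object of type $L^{\otimes n}$ is a retract of an object of type $L'\otimes L^{\otimes(n-1)}$, and $L\simeq L'$. We may now put $e(w/n):=L_n^{\otimes w}$.
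\end{proof}

\subsection{Real slopes}
Put $\cT_a:=e(a)\otimes\cT_0$ and $X(a):=e(a)\otimes X$. Since $e(1/n)\in\loc{J_n^{(1)}}\subset\cP$, we have $\cT_a\subset\cP$ for $a\ge0$. Twisting Proposition~\ref{prop:zero}(i) gives
\begin{equation}\label{eq:pos}
C(X,Z)=0\qquad\text{for }X\in\cT_a\text{ and }Z\in e(a)\otimes\cP,
\end{equation}
and in particular for $Z\in\cT_b$ with $b\ge a$. Fix isomorphisms $HH(e(a))\simeq\bbQ$. For $a\le b$ there is then a unique map $\tau:e(a)\to e(b)$ which is the identity on $HH$.

\begin{lemma}\label{lem:cont}
The map $\colim_ne(-1/n)\to e$ is invertible.
\end{lemma}

\begin{proof}
Let $Z$ be its cone. Then $HH(Z)=0$, and $Z\in e(a)\otimes\cP$ for every $a<0$. By \eqref{eq:pos}, $\Hom(\cT_a,Z)=0$ for $a<0$. On the other hand $N$, and hence $e$, belongs to $\loc{\cT_a:a<0}$, by \eqref{eq:colimN}, \eqref{eq:XY} and Proposition~\ref{prop:rat}. So $Z$ belongs to this subcategory too, and $Z=0$.
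\end{proof}

For real $a$, define $e(a):=\colim_ie(a_i)$, where $(a_i)$ is a strictly increasing sequence of rationals converging to $a$. This does not depend on the sequence, and by Lemma~\ref{lem:cont} it agrees with the old definition for $a\in\bbQ$. Taking colimits, we get $e(a)\otimes e(b)\simeq e(a+b)$, $HH(e(a))\simeq\bbQ$, and $e(a)\in\cP$ for $a\ge0$. So \eqref{eq:pos} and the definition of $\tau$ extend to real indices, and $e(a)\simeq\colim_{b<a}e(b)$.

\begin{lemma}\label{lem:neg}
$K(X)=0$ for all $X\in\cT_a$ with $a\le0$.
\end{lemma}

\begin{proof}
We have $K(X_n)=0$, by d\'evissage \cite{Qui} and the vanishing of the negative $K$-groups of noetherian abelian categories \cite{Sch}. For $w>0$ with $n\nmid w$, the retract $B_n^{(-w)}$ of $X_n$ generates $\cT_{-w/n}$. This settles a dense set of negative slopes. The others follow because $K$ preserves colimits.
\end{proof}

For $X\in\Nil$ and $a\in\bbR$, put
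\[
F^a(X):=K(E(-a)\otimes X),\qquad G^a(X):=\Hom(e,E(-a)\otimes X)\simeq\Hom(\Lambda(a),X).
\]
Restriction along $\iota$ gives a map $\iota^*:F^a\to G^a$. Moreover $F^a\simeq\colim_{b>a}F^b$ and $G^a\simeq\lim_{b<a}G^b$.

\begin{lemma}\label{lem:inter}
For $n\ge2$ there are maps $\sigma:\pi_*G^a(X)\to\pi_*F^{a-1/n}(X)$ with $\iota^*\sigma=\tau$ and $\sigma\iota^*=\tau$. Consequently:
\begin{itemize}
\item[(i)] $F^a(X)\simeq\colim_{b>a}G^b(X)$;
\item[(ii)] $\Hom(\cT_a,\cT_c)=0$ for $a>c$.
\end{itemize}
\end{lemma}

\begin{proof}
The object $E(1/n)\simeq\Sigma^{-1}J_n^{(1)}$ is a retract of $\Sigma^{-1}Y_n$. By \eqref{eq:good} and \eqref{eq:pos}, the map $\iota^*:K(E(1/n))\to\Hom(e,E(1/n))$ is an equivalence. So the composite of the unit $e\to E$ with $\tau$ extends to a map $\kappa:\one\to E(1/n)$. Given $f:\Sigma^ie\to E(-a)\otimes X$, let $\sigma(f)$ be the composite
\[
\Sigma^i\one\xrightarrow{\ \kappa\ }E(1/n)\otimes\Sigma^ie\xrightarrow{\id\otimes f}E(1/n)\otimes E(-a)\otimes X\longrightarrow E(1/n-a)\otimes X ,
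\]
where the last map is the multiplication of $E$. On objects of $\Nil$, tensoring with $\kappa$ is the same as tensoring with $\kappa\iota$. Both identities therefore follow from the unit axiom of $E$.

The identities give (i). For (ii), let $X\in\cT_c$. By Lemma~\ref{lem:neg}, $F^b(X)=0$ for $b\ge c$. So the transition maps between the $G^b(X)$ with $c<b<a$ vanish on homotopy groups, and $G^a(X)=0$. As $\Lambda(a)$ generates $\cT_a$, we are done.
\end{proof}

\subsection{Conclusion of the proof}
Consider the symmetric monoidal $\infty$-category of pairs consisting of an object $L\in\Nil$ and an isomorphism $HH(L)\simeq\bbQ$. The pairs with $L\simeq e(a)$ for some $a$ form a full subcategory which is closed under tensor products. By \eqref{eq:pos} and Lemma~\ref{lem:inter}(ii), its mapping spaces are contractible for $a\le b$ and empty for $a>b$. So this subcategory is the ordered group $(\bbR,\le,+)$, and we obtain a symmetric monoidal functor $\bbR\to\Nil$. Together with the inclusion $\Mix=\cT_0\subset\Nil$, it extends to a colimit preserving symmetric monoidal functor
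\[
\Phi_0:\Fun(\bbR^{\mathrm{op}},\Mix)\to\Nil .
\]
By construction $HH\circ\Phi_0$ is the colimit functor.

The object $m(a)$ is the colimit of the functors represented by the numbers $b<a$, so $\Phi_0(m(a))\simeq e(a)$. We have $(m(0)\otimes F)(a)\simeq\colim_{b>a}F(b)$. Thus $\Pers$ is the image of the idempotent functor $m(0)\otimes-$, which is right adjoint to the inclusion of $\Pers$. The restriction $\Phi$ of $\Phi_0$ to $\Pers$ is symmetric monoidal, because $\Phi_0(m(0))\simeq e$.

Let $\Psi_0$ be the right adjoint of $\Phi_0$. The right adjoint of $\Phi$ is $\Psi=m(0)\otimes\Psi_0$. The underlying complex of $\Psi_0(X)(a)$ is $G^a(X)$. By Lemma~\ref{lem:inter}(i), the underlying complex of $\Psi(X)(a)$ is $F^a(X)$. In particular $\Psi$ preserves colimits.

By \eqref{eq:pos} and Lemma~\ref{lem:inter}(ii), $\Psi_0(e(a))$ is the functor represented by $a$. So the unit $m(a)\to\Psi\Phi(m(a))$ is invertible. The $m(a)$ generate $\Pers$, and therefore $\Phi$ is fully faithful.

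A pure object is determined by its type and its Hochschild homology. So the formula for $\rU(J_n)$ follows from \eqref{eq:HH}, \eqref{eq:XY} and Proposition~\ref{prop:rat}. The formula for $\rU(\bbQ[z])$ follows from Computation~1 and Lemma~\ref{lem:wt}(ii) when $j\ne0$, and from \eqref{eq:HH} when $j=0$. \qed

\section{Proof of Theorem~\ref{thm:2}}

\subsection{Complete intersections}
Put $\cT_{\ge0}:=\loc{e(a):a\ge0}$. The motives $X$ with $e\otimes X\in\cT_{\ge0}$ form a localizing subcategory $\cK$, closed under tensor products. We already know that $\cK$ contains $U(J_n)$, $U(\Lambda)$ and the motives of smooth schemes, and that the nil parts of the latter have slope $0$. The nil parts of the $J_n$ generate $\cT_{\ge0}$, by Theorem~\ref{thm:1} and Lemma~\ref{lem:cont}. So it remains to prove that $U(Z)\in\cK$ for every quasi-smooth $Z$.

For $\mu=(\mu_1,\dots,\mu_r)$ with all $\mu_i\ge1$, let $Z_\mu\subset\bbA^r$ be defined by the monomial $g=z_1^{\mu_1}\cdots z_r^{\mu_r}$.

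\begin{lemma}\label{lem:mono}
$U(Z_\mu)$ and $U(Z_\mu\on0)$ belong to $\cK$.
\end{lemma}

\begin{proof}
We use induction on $r$. The case $r=1$ is known, so let $r\ge2$. The open subschemes obtained by inverting some of the $z_i$ are empty, or are products of a torus with a monomial hypersurface in fewer variables. So their motives lie in $\cK$. By descent it suffices to treat $U(Z_\mu)$.

Grade $A=\bbQ[z_1,\dots,z_r]/(g)$ by giving $z_1$ weight $\mu_2$, $z_2$ weight $-\mu_1$, and the other variables weight $0$. The kernel of $\Perf A\to\Perf A[z_2^{-1}]$ is $\Perf D$, where $D$ is the endomorphism algebra of the Koszul complex $A[\zeta]$ with $d\zeta=z_2$. As a complex,
\[
D=A[\zeta]\oplus A[\zeta]\partial ,
\]
where $\partial=\partial/\partial\zeta$ has weight $\mu_1$. The homology of $A[\zeta]$ is free over $\bbQ[z_1,z_3,\dots,z_r]$ on $1$ and $\epsilon=\zeta g/z_2$, and $\epsilon$ has weight $0$. So $H(D)$ has weights $\ge0$, and the inclusion $\bbQ[z_3,\dots,z_r]\otimes\Lambda\to D_0$ is a quasi-isomorphism.

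By Lemma~\ref{lem:wt}(ii), $D^{(w)}\in\cT_{\ge0}$ for $w\le0$. The triangles $D^{(w)}\to A^{(w)}\to A[z_2^{-1}]^{(w)}$ then show that $A^{(w)}\in\cT_{\ge0}$ for $w\le0$. Exchanging $z_1$ and $z_2$ gives the same conclusion for $w\ge0$.
\end{proof}

Now let $Z$ be quasi-smooth. By descent we may assume that it is the derived zero locus of $f_1,\dots,f_c$ on a connected smooth scheme $S$. If all the $f_i$ vanish, then $U(Z)\simeq U(S)\otimes U(\Lambda)^{\otimes c}\in\cK$.

Otherwise, by (S2) and principalization \cite{Hir}, we may assume that the ideal $(f_1,\dots,f_c)$ is locally generated by a monomial $g$ in \'etale coordinates. Locally, a change of basis replaces $(f_1,\dots,f_c)$ by $(g,0,\dots,0)$. Then $Z$ is the product of the divisor $\{g=0\}$ with $\Spec\Lambda^{\otimes(c-1)}$. Stratify this divisor according to which of the coordinates occurring in $g$ vanish. By localization and (S3), its motive is a finite extension of motives $U(W)\otimes U(Z_\mu\on0)$ with $W$ smooth. These lie in $\cK$ by Lemma~\ref{lem:mono}. This proves item~(i).

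\subsection{Infinite slope}
The category $\cT_\infty:=\loc{e(\infty)}$ is the image under $\Phi$ of the constant functors. So $HH:\cT_\infty\to\Mix$ is an equivalence. We show that $\cT_\infty$ is a $\otimes$-ideal by a differentiation argument in the style of \cite{DM}.

For a dg algebra $A$ and a bimodule $M$, let $t(A,M)$ be the cone of $U(A)\to U(T_AM)$, where $T_AM$ is the derived tensor algebra. For an $(A,B)$-bimodule $P$ and a $(B,A)$-bimodule $Q$ there is a natural equivalence
\begin{equation}\label{eq:cyc}
t(A,P\otimes_BQ)\simeq t(B,Q\otimes_AP).
\end{equation}
Indeed, let $T$ be the tensor algebra of $P\oplus Q$ over $A\times B$, and let $p$ be the unit of $A$. Then $pTp=T_A(P\otimes_BQ)$. The module $Tp\otimes_{pTp}pT$ is the summand of $T$ spanned by the paths through $A$, and its complement is $B$. So $\Perf(pTp)\to\Perf T\to\Perf B$ is exact. Hence the left side of \eqref{eq:cyc} is $t(A\times B,P\oplus Q)$, and by symmetry so is the right side.

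Put $D(A,M):=\colim_j\Sigma^{-j}t(A,\Sigma^jM)$. This functor of $M$ is exact \cite[Ex.~6.1.1.28]{Lur} and preserves filtered colimits, so it preserves all colimits. Put $H:=D(\bbQ,\bbQ)$. Since $T_A(A\otimes V)=A\otimes T_\bbQ V$, we have $D(A,A)\simeq U(A)\otimes H$. By \eqref{eq:cyc},
\[
D(A,A\otimes A)\simeq D(\bbQ,A)\in\loc{H}.
\]
The bimodule $A\otimes A$ generates all bimodules, so $U(A)\otimes H\in\loc{H}$. The motives of dg algebras generate $\Mot$. Hence $\loc{H}$ is a $\otimes$-ideal.

Finally, $H\simeq\colim_j\Sigma^{-2j}\rU(\bbQ[z_j])$, with $z_j$ of degree $2j$. By Theorem~\ref{thm:1}, $H\in\loc{e(a):a\ge j}$ for every $j$. So $H\simeq\Phi(F)$, where $F$ is constant on each interval $(-\infty,j)$. Thus $F$ is constant and $H\in\cT_\infty$. The weight one part of $HH(T_\bbQ V)$ is $V\otimes\Lambda$, which is a natural summand and is exact in $V$. So $HH(H)\ne0$, and $\loc{H}=\cT_\infty$. This proves item~(ii). \qed

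\section{Proof of Theorem~\ref{thm:3}}

We saw that $\Psi$ preserves colimits, so each $F^{>a}HH$ is a localizing invariant. The projection map
\begin{equation}\label{eq:proj}
\Psi(X)\otimes F\longrightarrow\Psi(X\otimes\Phi F)
\end{equation}
is invertible when $F$ is one of the invertible generators $m(a)$. Hence it is invertible for all $F\in\Pers$. Together with Theorem~\ref{thm:2}(i) and the full faithfulness of $\Phi$, this gives item~(iii).

Let $X=e\otimes U(A)$. By Theorem~\ref{thm:2}(ii), $X\otimes e(\infty)$ lies in the image of $\Phi$. So \eqref{eq:proj} shows that the counit $\Phi\Psi(X)\to X$ becomes invertible after tensoring with $e(\infty)$. Applying $HH$, we get $\colim_a\Psi(X)(a)\simeq HH(A)$. If $A$ is connective, then $G^b(X)\simeq HH(A)$ for all $b\le0$, by \eqref{eq:pos}, and the transition maps are invertible in this range. This proves item~(i).

For a perfect mixed complex $V$, consider the natural map
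\[
K(V\otimes X)\simeq\colim_{b>0}K(V(-b)\otimes X)\longrightarrow\colim_{b>0}\Hom(V^\vee(b),X)\simeq\big(V\otimes\Psi(X)(0)\big)^{hS^1}.
\]
It is invertible for $V=E$ by Lemma~\ref{lem:inter}(i), and hence for all perfect $V$. For such $V$ the norm map identifies the target with $\Sigma(V\otimes\Psi(X)(0))_{hS^1}$. Passing to filtered colimits in $V$, and replacing $X$ by $X(a)$, we obtain
\[
K\big(V(a)\otimes U(A)\big)\simeq\Sigma\big(V\otimes F^{>-a}HH(A)\big)_{hS^1}
\]
for all $V\in\Mix$ and $a\in\bbR$. The case $V(a)=e$ is the first formula of item~(ii). The case $V=\Lambda$, combined with the decompositions of Theorem~\ref{thm:1}, gives the other two. \qed

\section{Proof of Theorem~\ref{thm:4}}

We use the following fact \cite[Prop.~2.12]{Bal1}: for a morphism $f$ in a tensor triangulated category, the objects $W$ such that $f^{\otimes m}\otimes W=0$ for some $m$ form a thick subcategory. After shifting $Y$, we may assume that $f$ is a map $\one\to Y$.

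\subsection{The case $k=\bbQ$}
Since $f$ vanishes in $KH_0(Y)$, it lifts to $e\otimes Y$. We now use Lemma~\ref{lem:cont}, the compactness of $\one$, and the fact that $\bbQ\in\Mix$ is a filtered colimit of perfect objects. They give a number $\varepsilon>0$, a perfect $V$ with a map $V\to e$, and a factorization of $f$ as
\[
\one\xrightarrow{\ g\ }V(-\varepsilon)\otimes Y\longrightarrow e(-\varepsilon)\otimes Y\xrightarrow{\ \iota\tau\ }Y .
\]
Let $g':\one\to e(-\varepsilon)\otimes Y$ be the composite of the first two maps.

By Theorem~\ref{thm:2}(ii), $f\otimes E\otimes e(\infty)$ is a morphism of $\cT_\infty$. Its image $HH(f)\otimes E$ in $\Mix$ is zero, because $f$ vanishes in $HH_0(Y)$. So this morphism is zero. As $V\in\langle E\rangle$, we get $f^{\otimes m}\otimes V\otimes e(\infty)=0$ for some $m$. Hence $g\otimes f^{\otimes m}$ is killed by the map $V(-\varepsilon)\to V\otimes e(\infty)$. Since $\one$ is compact, there is an integer $r$ such that $g'\otimes f^{\otimes m}$ is killed by $\tau:e(-\varepsilon)\to e((r-1)\varepsilon)$.

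Now $f^{\otimes(r+1+m)}$ is the composite of
\[
g'^{\otimes r}\otimes(g'\otimes f^{\otimes m}):\one\longrightarrow e(-r\varepsilon)\otimes e(-\varepsilon)\otimes Y^{\otimes(r+1+m)}
\]
with the map induced by $\iota\tau:e(-r\varepsilon)\otimes e(-\varepsilon)\to\one$. The latter factors through
\[
\id\otimes\tau:e(-r\varepsilon)\otimes e(-\varepsilon)\to e(-r\varepsilon)\otimes e((r-1)\varepsilon).
\]
Therefore $f^{\otimes(r+1+m)}=0$.

\subsection{The general case}
Restriction of scalars $\Mot_k\to\Mot_\bbQ$ is lax symmetric monoidal and does not change $K$ or $KH$. So it suffices to show that some power of $f$ vanishes in Hochschild homology over $\bbQ$.

We have $HH(Y/k)\simeq\colim HH(Y/k_0)$, where $k_0$ runs through the finitely generated subfields of $k$. So $f$ vanishes in
\[
HH(Y/k_0)\simeq HH(Y/\bbQ)\otimes_{H}k_0,\qquad H:=HH(k_0/\bbQ),
\]
for some $k_0$. The algebra $H$ has homotopy groups $\Omega^i_{k_0/\bbQ}$, so it lies in the thick subcategory of $H$-modules generated by $k_0$. Hence some tensor power over $H$ of the class of $f$ in $HH(Y/\bbQ)$ is zero. The image of that power in $HH(Y^{\otimes m}/\bbQ)$ is the class of $f^{\otimes m}$. \qed

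\subsection{Proof of Corollary~\ref{cor:5}}
We use the following form of Kaledin's degeneration theorem, due to Mathew \cite{Mat} and stated for motives by Ramzi \cite[Thm.~2.1]{Ram}: if $Y\in\Mot_k$ is dualizable, then the circle action on $HH(Y/k)$ is trivial. In particular $HC^-_*(Y/k)$ has no $u$-torsion.

By duality, a morphism between compact objects is a class $f\in K_0(Y)$ with $Y$ compact. Suppose that $f$ vanishes in $KH_0(Y)$. Then it factors through $V\otimes Y$, where $V$ is the base change to $k$ of a perfect object of $\cT_0$. Since $u$ acts nilpotently on $V$, the class of $f$ in $HC^-_0(Y/k)$ is $u$-torsion, and hence zero. So $f$ vanishes in $HH_0(Y/k)$, and it is $\otimes$-nilpotent by Theorem~\ref{thm:4}.

A tensor triangulated functor with rigid source which detects $\otimes$-nilpotence of morphisms is surjective on spectra \cite[Thm.~1.3]{Bal2}. This gives the second assertion. Finally, if $X\in\Nil_k$ is compact, then $\id_X$ is $\otimes$-nilpotent. Since $X$ is dualizable, $X=0$. \qed

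\subsection{Proof of Proposition~\ref{prop:6}}
By Proposition~\ref{prop:zero} and \eqref{eq:HH}, $N\otimes N\simeq N\oplus\Sigma N$. So $\ECore^l=\langle\one,N\rangle$, and $\langle N\rangle$ is a $\otimes$-ideal in it. By Lemma~\ref{lem:neg} there are no non-zero maps from $\Core^l$ to $\langle N\rangle$. Hence $\Core^l\to\ECore^l/\langle N\rangle$ is an equivalence up to retracts. The open set of primes containing $N$ is therefore homeomorphic to $\Spc(\Core^l)$.

For $X\in\ECore^l$, the object $X\otimes N\in\cT_0$ is the mixed complex $HH(X)\otimes\bigoplus_{w\geq1}\Lambda$. It is zero if $HH(X)=0$, and otherwise it has a shift of $N$ as a retract. So a prime not containing $N$ must be the kernel of $HH$. Conversely, this kernel is prime by the K\"unneth formula, and it does not contain $N$. \qed

\end{document}
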